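# THE ISOMORPHISM PROBLEM FOR TOEPLITZ ALGEBRAS ON STRONGLY PSEUDO-CONVEX DOMAINS

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a smoothly bounded strongly pseudo-convex domain $\Omega$, let $\mathcal T(\Omega)$ be the $C^*$-algebra generated by all Toeplitz operators with bounded symbols on the Bergman space. We classify these algebras. Two of them are isomorphic if and only if there is a quasisymmetric homeomorphism between the boundaries that preserves the Brown–Douglas–Fillmore class of the Toeplitz extension. The self-maps of $\partial\Omega$ of this kind form the outer automorphism group of $\mathcal T(\Omega)$. The main step is the computation $K_0(\mathcal T(\Omega))\cong K^0(\partial\Omega)$. It follows that $\mathcal T(\Omega)$ depends only on the contact boundary, and that a domain in $\mathbf C^2$ has the Toeplitz algebra of the ball exactly when its closure is diffeomorphic to the closed ball.

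## 1. Introduction

A basic question about an operator algebra built from a domain is how much of the domain it remembers. We answer this question for the full Toeplitz algebra of a strongly pseudo-convex domain. We begin with the definitions and with what is already known.

Throughout, $\Omega\subset\mathbf C^n$, $n\ge1$, is bounded, connected and strongly pseudo-convex, with $C^\infty$ boundary $Z$. Primes indicate objects attached to a second such domain $\Omega'$, whose dimension may be different. For $g\in L^\infty(\Omega)$, the Toeplitz operator $T_g$ is the compression of multiplication by $g$ to the Bergman space $L^2_a(\Omega)$. These operators generate the *Toeplitz algebra* $\mathcal T=\mathcal T(\Omega)$, a $C^*$-algebra containing the compact operators $\mathcal K$. We write $\pi$ for the quotient map modulo $\mathcal K$.

For continuous symbols the answer is classical. Given $g\in C(Z)$, extend it continuously to $\overline\Omega$ and put
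$$\tau(g)=\pi(T_g).$$
This defines an injective $*$-homomorphism [25], and hence a class $[\tau]\in\operatorname{Ext}(Z)=K_1(Z)$. By [8], the algebras generated by continuous symbols are classified by the pair $(Z,[\tau])$ up to homeomorphism. Refining Boutet de Monvel's index theorem [6], Baum, Douglas and Taylor [3] proved that
$$[\tau]\ \text{ is the class of the spin}^c\text{ Dirac operator of }Z. \tag{1.1}$$

The algebra $\mathcal T$ is much larger. Following work on the ball by Suárez [24] and Xia [28,29], Wang and Xia [26] characterized its compact elements, found its essential commutant, and showed that $\pi(\mathcal T)$ is its own double commutant. Their theorems read the same on every $\Omega$. This raises the question whether the algebras themselves are the same. There are two obstacles.

(1) The quotient $\mathcal T/\mathcal K$ is neither separable nor commutative. In fact it has no characters (see Lemma 3.5), so there is no symbol map to which [8] could be applied.

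(2) In general there is no holomorphic change of variable between $\Omega$ and $\Omega'$, even near a boundary point. Thus there is no evident operator from one Bergman space to the other that could implement an isomorphism.

To state the results we need a metric $\varrho$ on $Z$. For $n\ge2$ it is the Carnot–Carathéodory metric, that is, the infimum of the lengths of complex-tangential curves. For $n=1$ we put $\varrho(x,x')=|x-x'|^{1/2}$. A homeomorphism $h:Z\to Z'$ is *quasisymmetric* if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
$$\frac{\varrho'(h(x),h(x_1))}{\varrho'(h(x),h(x_2))}\le\eta\left(\frac{\varrho(x,x_1)}{\varrho(x,x_2)}\right)$$
for all distinct $x,x_1,x_2\in Z$. We call $h$ *admissible* if it is quasisymmetric and $h_*[\tau]=[\tau']$.

**Theorem 1.1.** *The $C^*$-algebras $\mathcal T(\Omega)$ and $\mathcal T(\Omega')$ are isomorphic if and only if there is an admissible homeomorphism from $Z$ onto $Z'$. More precisely:*

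(i) *For each $*$-isomorphism $\alpha:\mathcal T(\Omega)\to\mathcal T(\Omega')$ there is a unique homeomorphism $h=h_\alpha$ such that the induced map $\bar\alpha$ modulo $\mathcal K$ satisfies*
$$\bar\alpha(\tau(g\circ h))=\tau'(g),\qquad g\in C(Z'). \tag{1.2}$$
*This homeomorphism is admissible.*

(ii) *Every admissible homeomorphism is of the form $h_\alpha$.*

Let $\operatorname{Out}(\mathcal T)$ be the group of $*$-automorphisms of $\mathcal T$ modulo those implemented by unitaries in $\mathcal T$.

**Theorem 1.2.** *The map $\alpha\mapsto h_\alpha$ induces an isomorphism of $\operatorname{Out}(\mathcal T(\Omega))$ onto the group of admissible homeomorphisms of $Z$.*

The existence statements rest on the next theorem. It says that, up to stable equivalence, arbitrary bounded symbols produce no more projections than continuous symbols do.

**Theorem 1.3.** *The maps $\tau$ and $\pi$ induce isomorphisms*
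$$K^0(Z)\ \cong\ K_0(\mathcal T/\mathcal K)\ \cong\ K_0(\mathcal T).$$

Here are some concrete consequences. We write $\mathbf B_n$ for the unit ball.

**Corollary 1.4.** (a) *If $n\ge2$ and $Z$, $Z'$ are isomorphic as cooriented contact manifolds, then $\mathcal T(\Omega)\cong\mathcal T(\Omega')$. In particular, $\mathcal T(\Omega)\cong\mathcal T(\mathbf B_n)$ for every strongly convex $\Omega$.*

(b) *For $n=1$, the number of boundary curves is a complete invariant of $\mathcal T(\Omega)$.*

(c) *For $n=2$, we have $\mathcal T(\Omega)\cong\mathcal T(\mathbf B_2)$ if and only if $\overline\Omega$ is diffeomorphic to $\overline{\mathbf B}_2$.*

(d) *$\operatorname{Out}(\mathcal T(\mathbf B_n))$ is the group of orientation-preserving quasisymmetric homeomorphisms of the sphere. For every $\Omega$, the group $\operatorname{Out}(\mathcal T(\Omega))$ can move any point of $Z$ to any other point of the same component.*

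Thus the lack of symmetry that had to be overcome in [26] belongs to the domain and is not shared by its Toeplitz algebra.

Let us indicate the closest earlier work. Muhly and Xia [21] studied the circle homeomorphisms that induce automorphisms of the Toeplitz algebra on the Hardy space. Chirvasitu [9] proved rigidity theorems for continuous symbols on bounded symmetric domains. On such domains Hagger [18] related the full Toeplitz algebra to band-dominated operators.

We will realize $\mathcal T$ as a corner of a uniform Roe algebra. The rigidity of uniform Roe algebras is due to Špakula and Willett [23] and, in general, to [2]. Braga and Vignati [7] determined their outer automorphisms under property A. Section 4 adapts ideas from that theory. The corner carries an index that the Roe algebra does not see, and the main work is to show that this index is the only additional invariant. The geometric reason is exponential contraction in negative curvature, which also underlies Gersten's vanishing theorem for $\ell^\infty$-cohomology [16]. For the $K$-theory of uniformly continuous functions in general, see Engel [14].

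The plan is as follows. Section 2 collects the geometry of $\Omega$. In Section 3 we identify $\mathcal T$ with the corner cut out by a full, properly infinite projection. Section 4 uses the theorems of [26] to construct $h_\alpha$ and to recognize the inner automorphisms.

Section 5 contains the local form of Theorem 1.3, which is proved by parallel transport on the Siegel domain. In Section 6 we transfer it to $\Omega$ through Darboux charts and assemble the pieces. Section 7 deals with obstacle (2): the required unitary comes from an equality of $K_0$-classes, with no change of variable.

## 2. The large-scale geometry of $\Omega$ and related facts

Fix a defining function $r$ as in [26], and let $d$ be the metric of [26, Section 2]. It is a complete Riemannian metric, given near $Z$ by the complex Hessian of $-\log(-r)$. By Graham's estimates [17], it is bi-Lipschitz equivalent to the Kobayashi metric. We write $D(z,R)$ for its open balls.

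For $z\in\Omega$, let $b(z)$ be a nearest point of $Z$, and put $y(z)=|z-b(z)|^{1/2}$. For a small $y_0>0$, the map $z\mapsto(b(z),y(z))$ identifies the collar $\{y<y_0\}$ with $Z\times(0,y_0)$. Balogh and Bonk [1] showed that the Kobayashi distance between $z$ and $w$ differs by a bounded amount from
$$2\log\frac{\varrho(b(z),b(w))+\max\{y(z),y(w)\}}{\sqrt{y(z)y(w)}}. \tag{2.1}$$
For $n=1$ this is classical. We mostly use the following consequence.

**Lemma 2.1.** *On any set of pairs $(z,w)$, the distance $d(z,w)$ is bounded if and only if the three quantities*
$$y(z)/y(w),\qquad y(w)/y(z),\qquad \varrho(b(z),b(w))/y(z)$$
*are bounded.*

A *quasi-isometry* is a map that distorts distances by at most a multiplicative and an additive constant, and whose image comes within a fixed distance of every point.

**Lemma 2.2.** [1,5] (a) *For every quasi-isometry $f:\Omega\to\Omega'$ there is a quasisymmetric homeomorphism $\partial f:Z\to Z'$ such that $f(z)\to\partial f(x)$ as $z\to x\in Z$.*

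(b) *Every quasisymmetric homeomorphism from $Z$ onto $Z'$ arises in this way.*

(c) *If $\Omega=\Omega'$ and $\partial f$ is the identity, then $\sup_zd(z,f(z))<\infty$.*

*Proof.* By (2.1), $\Omega$ is quasi-isometric to the hyperbolic cone over $(Z,\varrho)$, and its Gromov compactification is $\overline\Omega$. The space $Z$ is uniformly perfect, so its quasisymmetries are power quasisymmetries [19, Theorem 11.3]. Thus (a) and (b) are the boundary and extension theorems of [5, Sections 6–8].

By (2.1) and uniform perfectness, each $z$ lies within a fixed distance of all three sides of some ideal triangle. Under the hypothesis of (c), the stability of quasi-geodesics puts $f(z)$ within a fixed distance of the same three sides. This bounds $d(z,f(z))$. $\square$

A subset of $\Omega$ is *separated* if the distances between its distinct points are bounded below. It is a *lattice* if, in addition, it comes within a fixed distance of every point. For a separated set and a given $R$, the number of its points in a ball of radius $R$ is bounded [26, Lemma 2.11].

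The next lemma is a marriage argument of the kind used by Whyte [27].

**Lemma 2.3.** *Let $\Gamma$ and $\Lambda$ be lattices and let $N\in\mathbf N$. There is an injection $j:\Gamma\times\{1,\dots,N\}\to\Lambda$ with $\sup d(\gamma,j(\gamma,i))<\infty$.*

*Proof.* Suppose that every point is within distance $R$ of $\Lambda$. Take $0<\eta<1$ with $\eta\sup y<y_0$, and put
$$\Sigma_\gamma=\{z:\ y(z)=\eta y(\gamma),\ \varrho(b(z),b(\gamma))\le y(\gamma)\}.$$
Join $\gamma\in\Gamma$ to $\lambda\in\Lambda$ if $d(z,\lambda)\le R$ for some $z\in\Sigma_\gamma$. For fixed $\eta$, the edges have bounded length by Lemma 2.1.

If $\gamma$ and $\gamma_1$ are joined to the same $\lambda$, then $y(\gamma)$ and $y(\gamma_1)$ are comparable and $\varrho(b(\gamma),b(\gamma_1))\le Cy(\gamma)$, with constants independent of $\eta$. Hence each $\lambda$ has at most $M$ neighbors, where $M$ is independent of $\eta$.

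The space $Z$ has finitely many components, and none is a point. So there is a $c>0$ such that each ball in $Z$ of radius $t\le\sup y$ contains $NM$ points at mutual distances at least $ct$. If $\eta$ is small, Lemma 2.1 shows that each $\Sigma_\gamma$ contains $NM$ points more than $2R$ apart. Then each $\gamma$ has at least $NM$ neighbors.

Consequently a finite set $E\subset\Gamma$ has at least $N\operatorname{card}(E)$ neighbors. Hall's theorem for locally finite graphs gives $j$. $\square$

## 3. The Toeplitz algebra as a corner

Let $K(z,w)$ be the Bergman kernel and $k_z$ the normalized reproducing kernel. We write $(\xi\otimes\zeta)f=\langle f,\zeta\rangle\xi$ and
$$d\mu(z)=K(z,z)\,dv(z),\qquad \kappa(z,w)=|\langle k_z,k_w\rangle|,\qquad \omega(z)=|r(z)|^{n/2+1/4}.$$
Let $\mathrm{VO}_{\rm bdd}$ be the set of bounded continuous functions whose oscillation on $D(z,1)$ tends to $0$ as $z\to Z$. The oscillation on $D(z,R)$ then tends to $0$ for every $R$. This class contains $C(\overline\Omega)$.

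We collect what we need from Wang and Xia.

**Proposition 3.1.** [26] (a) *For each $a>0$ there are $C,s>0$ such that*
$$\int_{d(z,w)\ge R}\kappa(z,w)\omega(w)\,d\mu(w)+\sum_{\lambda\in\Lambda,\ d(z,\lambda)\ge R}\kappa(z,\lambda)\omega(\lambda)\le C2^{-sR}\omega(z)$$
*for all $z$, all $R\ge0$, and all sets $\Lambda$ whose distinct points are at least $a$ apart. Also, $\sup_z\mu(D(z,1))<\infty$.*

(b) *There are $c,C>0$ such that, if $d(z,w)<c$ and $f\in L^2_a(\Omega)$, then*
$$|\langle f,k_z-k_w\rangle|\le Cd(z,w)\|f1_{D(z,1)}\|.$$
*Moreover, $k_z\to0$ weakly as $z\to Z$.*

(c) *If $\Lambda$ is separated, the numbers $c_\lambda$ are bounded, and $\sup d(\lambda,t(\lambda))<\infty$, then $\sum_{\lambda}c_\lambda k_\lambda\otimes k_{t(\lambda)}\in\mathcal T$.*

(d) *If $X\in\mathcal T$ and $\langle Xk_z,k_z\rangle\to0$ as $z\to Z$, then $X$ is compact.*

(e) *Each of $\mathcal T$ and $\{T_g:g\in\mathrm{VO}_{\rm bdd}\}+\mathcal K$ is the commutant of the other modulo $\mathcal K$.*

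(f) *If $g\in\mathrm{VO}_{\rm bdd}$, then $\|T_gk_z-g(z)k_z\|\to0$ as $z\to Z$.*

In the numbering of [26], part (a) follows from Theorem 4.1 and Lemmas 3.8 and 4.2; small values of $R$ are covered by Lemmas 2.1, 2.11 and Proposition 2.6. Part (b) follows from Proposition 4.6 and Lemma 4.3. Parts (c)–(f) are Proposition 6.4, Theorem 1.2, Theorem 1.1 and Proposition 10.1.

Given a lattice $\Gamma$, define $S:L^2(\Omega)\to\ell^2(\Gamma)$ by $(Sf)(\gamma)=\langle f,k_\gamma\rangle$. It vanishes on the orthogonal complement of $L^2_a(\Omega)$. Identify $L^2(\Omega)$ with $L^2(\mu)$ by dividing by $K(w,w)^{1/2}$. Then the kernel of $S$ has modulus $\kappa(\gamma,w)$. Let $S_R$ be obtained by restricting this kernel to $d(\gamma,w)<R$. By Proposition 3.1(a) and the Schur test, $S$ is bounded and
$$\|S-S_R\|\to0\qquad(R\to\infty). \tag{3.1}$$

**Lemma 3.2.** *There is a lattice $\Gamma$ for which $S$ is bounded below on $L^2_a(\Omega)$.*

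*Proof.* Let $\Gamma$ be maximal among the sets whose distinct points are at least $\epsilon$ apart. Partition $\Omega$ into Borel sets $E_\gamma\subset D(\gamma,\epsilon)$. For small $\epsilon$ and $f\in L^2_a(\Omega)$, Proposition 3.1(a,b) gives
$$\begin{aligned}\|f\|^2=\int|\langle f,k_z\rangle|^2d\mu(z)&\le2\sum_\gamma\mu(E_\gamma)|\langle f,k_\gamma\rangle|^2+C\epsilon^2\int\|f1_{D(z,1)}\|^2d\mu(z)\\&\le C_1\|Sf\|^2+C_1\epsilon^2\|f\|^2,\end{aligned}$$
where $C_1$ is independent of $\epsilon$. Take $C_1\epsilon^2<1$. $\square$

Fix such a $\Gamma$. A *band operator* is a bounded operator on $\ell^2(\Gamma)$ whose matrix is supported within a bounded distance of the diagonal. The norm closure of the band operators is the *uniform Roe algebra* $\mathcal A$. It contains $\mathcal K$.

Functions on $\Omega$ act on $\ell^2(\Gamma)$ as diagonal operators. A function in $C(\overline\Omega)$ has compact commutator with every band operator. In this way $C(Z)$ maps into the center of $\mathcal A/\mathcal K$.

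**Proposition 3.3.** *There is an isometry $W:L^2_a(\Omega)\to\ell^2(\Gamma)$ such that $P=WW^*$ belongs to $\mathcal A$ and*
$$W\mathcal TW^*=P\mathcal AP.$$
*Moreover, $WT_g-gW$ is compact for every $g\in C(\overline\Omega)$.*

*Proof.* For $g\in L^\infty(\Omega)$, (3.1) shows that $ST_gS^*=SM_gS^*$ is the limit of the band operators $S_RM_gS_R^*$. Hence it belongs to $\mathcal A$. In particular $SS^*\in\mathcal A$.

By Lemma 3.2, the nonzero spectrum of $SS^*$ is bounded away from $0$. Put $a_0=\phi(SS^*)\in\mathcal A$, where $\phi(0)=0$ and $\phi(t)=t^{-1/2}$ for $t>0$. Then $W=a_0S$ is an isometry on $L^2_a(\Omega)$, and $WT_gW^*\in\mathcal A$ for every $g$. Thus $P\in\mathcal A$ and $W\mathcal TW^*\subset P\mathcal AP$.

A band operator $a$ is a finite sum of band operators with at most one nonzero entry in each row. So $S^*aS\in\mathcal T$ by Proposition 3.1(c). It follows that $W^*\mathcal AW\subset\mathcal T$, which gives the reverse inclusion.

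Finally, let $g\in C(\overline\Omega)$. The kernel of $S_RM_g-gS_R$ is that of $S_R$ multiplied by $g(w)-g(\gamma)$. On the set $d(\gamma,w)<R$, this factor tends to $0$ uniformly as $\gamma\to Z$. By the Schur test, the operator is a limit of finite-rank operators. Hence $ST_g-gS$ is compact on $L^2_a(\Omega)$. Since $[a_0,g]$ is compact, so is $WT_g-gW$. $\square$

**Corollary 3.4.** *If $X\in\mathcal T$, then $\langle Xk_w,k_z\rangle\to0$ as $d(z,w)\to\infty$.*

*Proof.* Proposition 3.1(a), applied to a one-point set, gives $\kappa(z,\gamma)\le C\omega(\gamma)/\omega(z)$. A second application gives
$$\sum_{\gamma\in\Gamma,\ d(z,\gamma)\ge R}\kappa(z,\gamma)^2\le C2^{-sR}.$$
Thus $Sk_z$ is concentrated near $z$, uniformly in $z$. We have $X=S^*aS$ with $a=a_0WXW^*a_0\in\mathcal A$. Now approximate $a$ by band operators in $\langle Xk_w,k_z\rangle=\langle aSk_w,Sk_z\rangle$. $\square$

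A projection is *full* if it lies in no proper closed ideal. It is *properly infinite* if it dominates two orthogonal projections, each Murray–von Neumann equivalent to itself.

**Lemma 3.5.** (a) *There are two isometries in $\mathcal A$ whose ranges are orthogonal and lie in the range of $P$. In particular, $P$ is full and properly infinite.*

(b) *The map $\pi_*:K_0(\mathcal A)\to K_0(\mathcal A/\mathcal K)$ is an isomorphism.*

*Proof.* (a) Let $\Lambda\subset\Gamma$ be maximal with mutual distances at least $R$. It is a lattice. The diagonal entries of $SS^*$ equal $1$. So if $R$ is large, the Schur test gives $1_\Lambda SS^*1_\Lambda\ge\frac12 1_\Lambda$.

Since $SS^*\le\|S\|^2P$, the operator $1_\Lambda P1_\Lambda$ is invertible on $\ell^2(\Lambda)$. Thus $v=P1_\Lambda(1_\Lambda P1_\Lambda)^{-1/2}$ belongs to $\mathcal A$, with $v^*v=1_\Lambda$ and $vv^*\le P$. Lemma 2.3 provides isometries $s_1,s_2\in\mathcal A$ with orthogonal ranges in $\ell^2(\Lambda)$. Take $vs_1$ and $vs_2$.

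(b) Following a geodesic ray, choose distinct points $\gamma_0,\gamma_1,\dots$ of $\Gamma$ with $d(\gamma_i,\gamma_{i+1})$ bounded. Shift along this sequence and fix all other basis vectors. The result is an isometry in $\mathcal A$ with one-dimensional cokernel. Hence $K_0(\mathcal K)\to K_0(\mathcal A)$ is zero. Since $K_1(\mathcal K)=0$, the assertion follows by exactness. $\square$

## 4. The boundary map of an isomorphism

Let $\alpha:\mathcal T\to\mathcal T'$ be a $*$-isomorphism. The compact operators form the smallest nonzero closed ideal in each algebra. Therefore $\alpha(X)=UXU^*$ for a unitary $U:L^2_a(\Omega)\to L^2_a(\Omega')$. Put
$$c(z,w)=\langle Uk_z,k'_w\rangle,\qquad z\in\Omega,\ w\in\Omega'.$$
The next two lemmas also apply to $U^*$.

**Lemma 4.1.** $\ \inf_z\sup_w|c(z,w)|>0$.

*Proof.* Suppose that $m_i=\sup_w|c(z_i,w)|$ tends to $0$. The map $z\mapsto k_z$ is norm continuous and the $k'_w$ span a dense subspace, so $z_i\to Z$. Passing to a subsequence, assume that the $z_i$ are distinct and separated and that $\sum m_i^2<\infty$.

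The operator $X=\sum k_{z_i}\otimes k_{z_i}$ belongs to $\mathcal T$. It is not compact, since $\langle Xk_{z_i},k_{z_i}\rangle\ge1$. But dominated convergence gives
$$\langle\alpha(X)k'_w,k'_w\rangle=\sum_i|c(z_i,w)|^2\to0\qquad(w\to Z').$$
This contradicts Proposition 3.1(d). $\square$

**Lemma 4.2.** *Given $\epsilon,R>0$, there is an $R'$ such that the conditions*
$$d(z,\zeta)\le R,\qquad|c(z,w)|\ge\epsilon,\qquad|c(\zeta,\xi)|\ge\epsilon$$
*imply $d'(w,\xi)\le R'$.*

*Proof.* Otherwise there are $z_i,\zeta_i,w_i,\xi_i$ satisfying these conditions with $d'(w_i,\xi_i)\to\infty$. Suppose that $z_i$ stayed in a compact set along a subsequence. Then so would $\zeta_i$. By Proposition 3.1(b), so would $w_i$ and $\xi_i$, which is impossible. Thus $z_i\to Z$. Since $Uk_{z_i}\to0$ weakly, we also have $w_i\to Z'$.

By weak convergence, we may pass to a subsequence in which the $z_i$ are distinct and separated and
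$$|c(z_i,w_j)|\le\epsilon^22^{-i-1},\qquad i\ne j,\quad i,j\ge1.$$
Then $X=\sum k_{z_i}\otimes k_{\zeta_i}$ belongs to $\mathcal T$, and for every $j$,
$$|\langle\alpha(X)k'_{\xi_j},k'_{w_j}\rangle|=\Big|\sum_ic(z_i,w_j)\overline{c(\zeta_i,\xi_j)}\Big|\ge\epsilon^2/2.$$
This contradicts Corollary 3.4. $\square$

By Lemma 4.1 there are $\epsilon>0$ and maps $f:\Omega\to\Omega'$, $f':\Omega'\to\Omega$ such that
$$|c(z,f(z))|\ge\epsilon,\qquad|c(f'(w),w)|\ge\epsilon.$$
By Lemma 4.2, both maps send pairs at bounded distance to pairs at bounded distance, and both compositions are at bounded distance from the identity. Since $d$ and $d'$ are length metrics, $f$ is a quasi-isometry.

**Lemma 4.3.** *For every $g\in\mathrm{VO}_{\rm bdd}(\Omega)$ there is a $g'\in\mathrm{VO}_{\rm bdd}(\Omega')$ such that $\alpha(T_g)-T_{g'}$ is compact and $g'(f(z))-g(z)\to0$ as $z\to Z$.*

*Proof.* Conjugation by $U$ maps the essential commutant of $\mathcal T$ onto that of $\mathcal T'$. So Proposition 3.1(e) gives a $g'$ with $UT_g-T_{g'}U$ compact. Apply Proposition 3.1(f) to $g$ and to $\overline{g'}$. As $z\to Z$,
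$$g(z)c(z,f(z))=\langle UT_gk_z,k'_{f(z)}\rangle+o(1)=g'(f(z))c(z,f(z))+o(1).$$
Now divide by $c(z,f(z))$. $\square$

*Proof of Theorem* 1.1(i). Put $h=\partial f$, which is quasisymmetric. Let $g_1\in C(\overline{\Omega'})$ and $g\in C(\overline\Omega)$ satisfy $g=g_1\circ h$ on $Z$, and take $g'$ from Lemma 4.3. Then $g'-g_1$ tends to $0$ at the boundary along $f(\Omega)$.

This function has vanishing oscillation, and $f(\Omega)$ comes within a fixed distance of every point. Hence $g'-g_1\to0$ at $Z'$, and $T_{g'-g_1}$ is compact. This proves (1.2).

By (1.2), the extensions $g\mapsto\tau(g\circ h)$ and $\tau'$ are unitarily equivalent. So $h_*[\tau]=[\tau']$. The uniqueness of $h$ follows from the injectivity of $\tau$. $\square$

**Proposition 4.4.** *An automorphism $\alpha$ of $\mathcal T$ is inner if and only if $h_\alpha$ is the identity.*

*Proof.* An inner automorphism fixes the central elements $\tau(g)$. Conversely, let $h_\alpha$ be the identity. By Lemma 2.2(c), $f$ is at bounded distance from the identity. Thus in Lemma 4.3 we have $g'-g\to0$ at $Z$. It follows that $[U,T_g]$ is compact for every $g\in\mathrm{VO}_{\rm bdd}$. By Proposition 3.1(e), $U\in\mathcal T$. $\square$

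## 5. Parallel transport on the Siegel domain

We first set up some notation. Let $F$ be a compact metric space. A *$C(F)$-algebra* is a $C^*$-algebra $\mathcal D$ with a unital $*$-homomorphism from $C(F)$ into the center of its multiplier algebra. If $F_2\subset F_1\subset F$ are closed and $Y=F_1\setminus F_2$, put
$$\mathcal D(Y)=C_0(F\setminus F_2)\mathcal D\,/\,C_0(F\setminus F_1)\mathcal D.$$
This depends only on the locally closed set $Y$. Multiplication defines a $*$-homomorphism $C_0(Y)\otimes\mathcal D\to\mathcal D(Y)$. Hence each $t\in K_0(\mathcal D)$ gives maps
$$K_j(C_0(Y))\to K_j(\mathcal D(Y)),\qquad x\mapsto x\cdot t. \tag{5.1}$$

**Definition 5.1.** A class $t\in K_0(\mathcal D)$ is *good* if, for every locally closed $Y\subset F$, the map (5.1) is surjective for $j=0$ and injective for $j=1$.

If $p\in\mathcal D$ is a full projection, then $(p\mathcal Dp)(Y)$ is a full corner of $\mathcal D(Y)$ for every $Y$. The inclusion of a full corner induces an isomorphism in $K$-theory. Therefore good classes of $p\mathcal Dp$ correspond to good classes of $\mathcal D$.

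Let $H$ be the Heisenberg group of dimension $2n-1$, with its Carnot–Carathéodory metric $\varrho_H$ and its dilations $\delta_y$. For $n=1$, take $H=\mathbf R$, $\varrho_H(x,x')=|x-x'|^{1/2}$ and $\delta_yx=y^2x$. The Siegel domain can be identified with the group
$$G=H\times(0,\infty),\qquad(x,y)(x',y')=(x\,\delta_y(x'),yy').$$
Give $G$ a left-invariant Riemannian metric. We have
$$(x,y)^{-1}(x',y')=(\delta_{1/y}(x^{-1}x'),y'/y).$$
Hence Lemma 2.1 also holds on $G$, with $b(x,y)=x$ and with $\varrho_H$ in place of $\varrho$.

The left-invariant vector fields on $G$ are spanned by $y\partial_y$ and the fields $y^mX$. Here $X$ is a left-invariant field on $H$, homogeneous of degree $m\in\{1,2\}$.

Let $C_u(G)$ be the algebra of bounded uniformly continuous functions. The group $G$ acts continuously on it by right translation. For a compact set $F\subset H$, put
$$N_\epsilon(F)=\{(x,y):\ \varrho_H(x,F)<\epsilon,\ y<\epsilon\},$$
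$$I_F=\Big\{f\in C_u(G):\ \lim_{\epsilon\to0}\sup_{N_\epsilon(F)}|f|=0\Big\},\qquad B_F=C_u(G)/I_F.$$
We set $I_\emptyset=C_u(G)$. The ideal $I_F$ is $G$-invariant.

Given $a\in C(F)$, extend it to a function in $C_c(H)$ and multiply by a cutoff in $y$ that equals $1$ near $0$ and vanishes for large $y$. This defines a $G$-invariant element of $B_F$, and makes $B_F$ a $C(F)$-algebra. Cutoffs in $x$ show that
$$B_F(F_1\setminus F_2)=I_{F_2}/I_{F_1}.$$
Smooth cutoffs of this product form have bounded left-invariant derivatives of all orders. So a bounded function on some $N_\epsilon(F)$ with bounded first left-invariant derivatives determines an element of $B_F$.

**Lemma 5.2.** *The class $[1]\in K_0(B_F)$ is good.*

*Proof.* Let $Y=F_1\setminus F_2$ and $I=I_{F_2}/I_{F_1}$.

*Surjectivity on $K_0$.* An element of $K_0(I)$ has the form $[p]-[p_0]$, where $p_0\in M_k(\mathbf C)$ and $p\in p_0+M_k(I)$ are projections. Lift $p$ to a self-adjoint $q\in p_0+M_k(I_{F_2})$.

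Average the right translates of $q$ against a smooth bump function near the identity. Then cut off $q-p_0$ near $F_2$. These operations change $q$ by an arbitrarily small amount. After them, $q$ has bounded left-invariant derivatives of all orders and equals $p_0$ on some $N_\epsilon(F_2)$.

For a sufficiently small $\epsilon$, functional calculus now gives a smooth projection-valued function $e$ on $N_{2\epsilon}(F_1)$. Its left-invariant derivatives are bounded, it equals $p_0$ on $N_{2\epsilon}(F_2)$, and it represents a projection close to $p$.

Use the coordinate $s=\log(\epsilon/y)\ge0$, and put $\Theta=[\partial_se,e]$. On each vertical ray in $N_\epsilon(F_1)$, solve the equation of parallel transport
$$\partial_su=\Theta u,\qquad u(x,0)=1.$$
Since $\Theta^*=-\Theta$ and $[\Theta,e]=\partial_se$, the solution is unitary and
$$e(x,s)=u(x,s)\,e(x,0)\,u(x,s)^*. \tag{5.2}$$
Also $u=1$ on $N_\epsilon(F_2)$.

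The essential point is that $u$ is uniformly continuous. Clearly $\partial_su$ is bounded. Let $X$ be a left-invariant field on $H$ of degree $m$. Then
$$\partial_s(u^*Xu)=u^*(X\Theta)u,$$
and $y^mX\Theta$ is bounded. Therefore
$$\|y^mXu(x,s)\|\le C\int_0^s\exp(-m(s-\sigma))\,d\sigma\le C.$$
Thus $u$ defines a unitary in $1+M_k(I)$. By (5.2), $[p]$ is the class of the projection $e(\cdot,0)|_{F_1}$, which lies in $p_0+M_k(C_0(Y))$.

*Injectivity on $K_1$.* Suppose that a unitary $v\in1+M_k(C_0(Y))$ has class zero in $K_1(I)$. After increasing $k$, there are unitaries $v=v_0,v_1,\dots,v_l=1$ in $1+M_k(I)$ with $\|v_i-v_{i+1}\|<1/10$.

Lift them to $1+M_k(I_{F_2})$, using the evident lifts of $v$ and $1$. Restrict the lifts to $F_1\times\{y\}$. As $y\to0$, these restrictions become arbitrarily close to unitary, and arbitrarily close to $1$ on $F_2$. Consecutive ones are eventually within $1/10$ of each other.

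Fix a small $y$ and perturb the intermediate restrictions so that they equal $1$ on $F_2$. Linear interpolation then joins $v$ to $1$ through invertible elements of $1+M_k(C_0(Y))$. $\square$

The crossed product $\mathcal E_F=B_F\rtimes G$ is again a $C(F)$-algebra. By exactness of full crossed products, $\mathcal E_F(Y)=B_F(Y)\rtimes G$.

**Proposition 5.3.** *The group $K_0(\mathcal E_F)$ contains a good class.*

*Proof.* Connes' Thom isomorphism [10] is an isomorphism $K_j(B)\cong K_{j+1}(B\rtimes\mathbf R)$, natural for equivariant $*$-homomorphisms. The group $G$ is an iterated semidirect product of $2n$ copies of $\mathbf R$. So there are natural isomorphisms
$$K_j(B)\cong K_j(B\rtimes G).$$
Here it matters that the dimension of $G$ is even. In particular, $K_0(C^*(G))=\mathbf Zt_0$ for some $t_0$, and $K_1(C^*(G))=0$.

Apply naturality to $C_0(Y)\to B_F(Y)$, where $G$ acts trivially on $C_0(Y)$. By Lemma 5.2, the map
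$$C_0(Y)\otimes C^*(G)\to\mathcal E_F(Y)$$
is surjective on $K_0$ and injective on $K_1$. By the Künneth theorem [4, Theorem 23.1.3], the exterior product with $t_0$ is an isomorphism from $K_j(C_0(Y))$ onto $K_j(C_0(Y)\otimes C^*(G))$. Hence the image of $t_0$ in $K_0(\mathcal E_F)$ is good. $\square$

## 6. Projections in the Toeplitz algebra

In this section $\mathcal D=\mathcal T/\mathcal K$. By Proposition 3.3 and Lemma 3.5, it is a full corner of $\mathcal A/\mathcal K$ as a $C(Z)$-algebra.

By Darboux's theorem, each point of $Z$ has an open neighborhood $O$ with a contact diffeomorphism onto an open subset of $H$. For $n=1$ we use an arclength chart. After shrinking $O$, the chart is bi-Lipschitz for $\varrho$ and $\varrho_H$. We call such an $O$ a *Darboux chart* and identify it with its image.

**Lemma 6.1.** *Let $F$ be a compact subset of a Darboux chart $O$. Then $(\mathcal A/\mathcal K)(F)$ is isomorphic, as a $C(F)$-algebra, to a full corner of $\mathcal E_F$.*

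*Proof.* Represent $\mathcal E=C_u(G)\rtimes G$ on $L^2(G)$ by multiplications and the right regular representation. This representation is faithful, because $G$ is amenable and the translates of evaluation at the identity separate the elements of $C_u(G)$. Its image is the closure of the integral operators whose kernels are bounded, uniformly continuous, and supported within a bounded distance of the diagonal (compare [15]). Indeed, these are exactly the kernels $(g,g')\mapsto\Phi(g^{-1}g')(g)$ with $\Phi\in C_c(G,C_u(G))$.

Step I. We construct the corner. Let
$$\Gamma_O=\{\gamma\in\Gamma:\ b(\gamma)\in O,\ y(\gamma)<y_0\}.$$
By Lemma 2.1 and its version on $G$, the map $\gamma\mapsto(b(\gamma),y(\gamma))$ from $\Gamma_O$ to $G$ preserves boundedness of distances in both directions. In particular, its image has a bounded number of points in each ball of a given radius. Moving these points one at a time by distances at most $1$, we obtain an injection $\psi:\Gamma_O\to G$ with separated image $\Lambda$. For small $\epsilon$, every point of $N_\epsilon(F)$ is within a fixed distance of $\Lambda$.

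Let $L_g$ denote left translation. Choose a unit vector $\xi\in C_c(G)$ whose translates $L_\lambda\xi$, $\lambda\in\Lambda$, have disjoint supports. Define an isometry
$$V:\ell^2(\Gamma_O)\to L^2(G),\qquad V1_{\{\gamma\}}=L_{\psi(\gamma)}\xi.$$
The description by kernels shows that $q=VV^*\in\mathcal E$, and that $a\mapsto VaV^*$ maps $1_{\Gamma_O}\mathcal A1_{\Gamma_O}$ onto $q\mathcal Eq$.

Put $\Gamma_\epsilon=\{\gamma\in\Gamma:\varrho(b(\gamma),F)<\epsilon,\ y(\gamma)<\epsilon\}$. The norms of the images of $a\in\mathcal A$ in $(\mathcal A/\mathcal K)(F)$ and of $T\in\mathcal E$ in $\mathcal E_F$ are
$$\lim_{\epsilon\to0}\|a1_{\Gamma_\epsilon}\|\qquad\text{and}\qquad\lim_{\epsilon\to0}\|T1_{N_\epsilon(F)}\|.$$
This is because the complementary cutoffs are approximate units for the two ideals.

For each small $\epsilon$ there is an $\epsilon'$ such that $V$ maps $\ell^2(\Gamma_{\epsilon'})$ into $L^2(N_\epsilon(F))$, and $V^*$ maps $L^2(N_{\epsilon'}(F))$ into $\ell^2(\Gamma_\epsilon)$. Hence the two norms agree when $T=VaV^*$. Since $1_{\Gamma_O}$ represents the unit of $(\mathcal A/\mathcal K)(F)$, we obtain
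$$(\mathcal A/\mathcal K)(F)\cong q\mathcal E_Fq.$$
On the support of $L_{\psi(\gamma)}\xi$ we have $\varrho_H(x,b(\gamma))=O(y(\gamma))$. So the isomorphism respects the action of $C(F)$.

Step II. We show that $q$ is full in $\mathcal E_F$. Choose $\theta\in C_c(G)$ with $0\le\theta\le1$ and $\theta=1$ on a large ball about the identity. Put
$$\theta_\lambda=L_\lambda\theta\Big/\max\Big\{1,\sum_{\nu\in\Lambda}L_\nu\theta\Big\}.$$
Then $\sum\theta_\lambda=1$ on some $N_\epsilon(F)$. Let $T$ have a kernel of the kind described above. It has the same image in $\mathcal E_F$ as $\sum\theta_\lambda T$.

The kernels of the operators $L_\lambda^*\theta_\lambda TL_\lambda$ are uniformly bounded, equicontinuous, and supported in one compact set. Let $\delta>0$. By the Arzelà–Ascoli and Stone–Weierstrass theorems, they are uniformly within $\delta$ of kernels
$$\sum_{i,j=1}^lc_{ij}(\lambda)\,\xi_i(g)\overline{\xi_j(g')}.$$
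Here the $c_{ij}$ are bounded functions of $\lambda$. The functions $\xi_i\in C_c(G)$ do not depend on $\lambda$, and their supports lie in a compact set independent of $\delta$.

Define $V_i$ as we defined $V$, with $\xi_i$ in place of $\xi$. Since $\Lambda$ is separated, $\sum\theta_\lambda T$ is within $C\delta$ of
$$\sum_{i,j}V_ic_{ij}V_j^*=\sum_{i,j}(V_ic_{ij}V^*)\,q\,(VV_j^*).$$
Both factors in parentheses belong to $\mathcal E$. Thus $q$ is full in $\mathcal E_F$. $\square$

**Proposition 6.2.** *If $F$ is a closed Euclidean ball in a Darboux chart, then $[1]\in K_0(\mathcal D(F))$ is good.*

*Proof.* By Lemma 6.1 and Proposition 5.3, there is a good class $t\in K_0(\mathcal D(F))$. Since $K^0(F)=\mathbf Z$, the case $Y=F$ of Definition 5.1 gives $[1]=mt$ for an integer $m$.

Let $Y$ be the interior of $F$ in $Z$. Then $\mathcal D(Y)$ is an ideal of $\mathcal D$, which is a subalgebra of the Calkin algebra. So the Fredholm index is defined on $K_1(\mathcal D(Y))$. Let $\beta$ be the Bott generator of $K_1(C_0(Y))$. The index of $\beta\cdot[1]$ is the pairing of $\beta$ with $[\tau]$. By (1.1) this is $\pm1$. Hence
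$$\pm1=\operatorname{ind}(\beta\cdot[1])=m\operatorname{ind}(\beta\cdot t).$$
Therefore $m=\pm1$, and $[1]$ is good. $\square$

Let $p\in M_k(\mathcal A/\mathcal K)$ be a projection. Since $C(Z)$ is central, $g\mapsto gp$ is a $*$-homomorphism from $C(Z)$ into a Calkin algebra. It has a class in $\operatorname{Ext}(Z)$; as usual, it need not be unital or injective. This class is additive in $p$. It is unchanged under equivalence of projections, since the implementing partial isometry commutes with $C(Z)$. We obtain a homomorphism
$$\operatorname{ext}:K_0(\mathcal D)=K_0(\mathcal A/\mathcal K)\to K_1(Z).$$
By Proposition 3.3, $\operatorname{ext}[\pi(P)]=[\tau]$. More generally, by the definition of the cap product,
$$\operatorname{ext}(\tau_*x)=x\cap[\tau],\qquad x\in K^0(Z). \tag{6.1}$$

*Proof of Theorem* 1.3. Cover $Z$ by the interiors $O_1,\dots,O_l$ of balls as in Proposition 6.2. Put $F_0=Z$, $F_i=Z\setminus(O_1\cup\dots\cup O_i)$ and $Y_i=F_{i-1}\setminus F_i$. The map $\tau$ gives a commutative diagram with exact rows
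$$\begin{array}{ccccccc}
K_0(C_0(Y_i))&\to&K_0(C(F_{i-1}))&\to&K_0(C(F_i))&\to&K_1(C_0(Y_i))\\
\downarrow&&\downarrow&&\downarrow&&\downarrow\\
K_0(\mathcal D(Y_i))&\to&K_0(\mathcal D(F_{i-1}))&\to&K_0(\mathcal D(F_i))&\to&K_1(\mathcal D(Y_i)).
\end{array}$$
Since $Y_i\subset O_i$, the first vertical arrow is surjective and the fourth is injective. By the four lemma, if the third is surjective then so is the second. Starting from $F_l=\emptyset$, we find that $\tau_*:K^0(Z)\to K_0(\mathcal D)$ is surjective.

On a closed spin$^c$ manifold, cap product with the Dirac class is an isomorphism. This is Poincaré duality in $K$-theory [20]. By (1.1) and (6.1), $\operatorname{ext}\circ\tau_*$ is an isomorphism. Hence both $\tau_*$ and $\operatorname{ext}$ are isomorphisms.

Finally, $\mathcal T$ is a full corner of $\mathcal A$. So Lemma 3.5(b) shows that $\pi_*:K_0(\mathcal T)\to K_0(\mathcal D)$ is an isomorphism. $\square$

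The same proof gives the following.

**Corollary 6.3.** *The map $\operatorname{ext}\circ\pi_*:K_0(\mathcal A)\to K_1(Z)$ is an isomorphism.*

## 7. The construction of isomorphisms

We use a theorem of Cuntz ([11]; see [22, Proposition 4.1.4]): two full, properly infinite projections in a $C^*$-algebra are Murray–von Neumann equivalent if they have the same $K_0$-class.

*Proof of Theorem* 1.1(ii). Let $h$ be admissible. By Lemma 2.2(b), $h=\partial f$ for a quasi-isometry $f$. Send each $\gamma\in\Gamma$ to a point of $\Gamma'$ nearest to $f(\gamma)$. This map is at most $N$-to-one for some $N$. By Lemma 2.3, a bounded change makes it an injection $j:\Gamma\to\Gamma'$.

Let $J:\ell^2(\Gamma)\to\ell^2(\Gamma')$ be the induced isometry. The map $j$ preserves boundedness of distances in both directions. Therefore
$$J\mathcal AJ^*=1_{j(\Gamma)}\mathcal A'1_{j(\Gamma)}.$$
Put $Q=JPJ^*\in\mathcal A'$.

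The set $j(\Gamma)$ is a lattice. So Lemma 2.3 gives an isometry $s\in\mathcal A'$ with range in $\ell^2(j(\Gamma))$. Let $v_1,v_2$ be the isometries of Lemma 3.5(a). Then $Jv_1J^*s$ and $Jv_2J^*s$ are isometries in $\mathcal A'$ with orthogonal ranges in the range of $Q$. Thus $Q$, like $P'$, is full and properly infinite.

Let $g'\in C(\overline{\Omega'})$ and $g\in C(\overline\Omega)$ satisfy $g=g'\circ h$ on $Z$. Then $g'(j(\gamma))-g(\gamma)\to0$ as $\gamma\to Z$, so
$$Jg-g'J\ \text{ is compact.} \tag{7.1}$$
Consequently
$$\operatorname{ext}[\pi(Q)]=h_*[\tau]=[\tau']=\operatorname{ext}[\pi(P')].$$
By Corollary 6.3, $[Q]=[P']$ in $K_0(\mathcal A')$. Cuntz's theorem gives a $v\in\mathcal A'$ with $v^*v=Q$ and $vv^*=P'$.

The operator
$$U=(W')^*vJW$$
is a unitary from $L^2_a(\Omega)$ onto $L^2_a(\Omega')$. By Proposition 3.3,
$$U\mathcal TU^*=(W')^*v(Q\mathcal A'Q)v^*W'=(W')^*P'\mathcal A'P'W'=\mathcal T'.$$
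The commutator $[v,g']$ is compact. Together with (7.1) and Proposition 3.3, this shows that $UT_g-T_{g'}U$ is compact. Thus conjugation by $U$ satisfies (1.2). $\square$

*Proof of Theorem* 1.2. By (1.2), the map $\alpha\mapsto h_\alpha$ is a group homomorphism. Theorem 1.1 identifies its range, and Proposition 4.4 identifies its kernel. $\square$

*Proof of Corollary* 1.4. (a) A contact diffeomorphism is bi-Lipschitz for the Carnot–Carathéodory metrics, and hence quasisymmetric. The spin$^c$ structure in (1.1) comes from the complex structure on the contact distribution. That complex structure is compatible with the symplectic form given by the Levi form, so the cooriented contact structure determines it up to homotopy. Therefore a contact diffeomorphism preserving the coorientations is admissible.

A strongly convex domain can be deformed to the ball through strongly convex domains. Gray's stability theorem then provides such a diffeomorphism.

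(b) Homeomorphic boundaries have the same number of curves. Conversely, a diffeomorphism preserving the boundary orientations is admissible by (1.1).

(c) Either condition implies that $Z$ is homeomorphic, and hence diffeomorphic, to $S^3$. Suppose that this is so. By Eliashberg's theorems [12,13], the contact structure on $Z$ is the standard one and $\overline\Omega$ is diffeomorphic to the closed ball. Composing with complex conjugation on $S^3$ if necessary, we can arrange that the contact diffeomorphism preserves the coorientations. Now apply (a).

(d) On the sphere, $[\tau]$ generates $K_1(S^{2n-1})=\mathbf Z$, and a homeomorphism acts on this group by its degree. This proves the first assertion. For the second, contact isotopies (ordinary isotopies if $n=1$) act transitively on each component of $Z$, and they consist of admissible maps. $\square$

**Remark 7.1.** By Proposition 3.1(e), a unitary carries $\mathcal T$ onto $\mathcal T'$ exactly when it carries the algebras $\{T_g:g\in\mathrm{VO}_{\rm bdd}\}+\mathcal K$ onto each other. So the criterion of Theorem 1.1 also classifies the essential commutants found in [26].

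**Remark 7.2.** The index condition comes from the projection $P$. The map $g\mapsto g\circ b$ lifts the central copy of $C(Z)$ to $\mathcal A$, so Corollary 6.3 gives $[1]=0$ in $K_0(\mathcal A)$. By Theorem 1.3, $[1]\ne0$ in $K_0(\mathcal T)$. Hence $\mathcal T$ is Morita equivalent to $\mathcal A$ but is never isomorphic to it.
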